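\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{subthm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{subdefn}[subthm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\F}{\mathbb F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Semicircular Perturbations]{Semicircular Perturbations and Property T Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the von Neumann algebra generated by a small semicircular
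perturbation of a Kazhdan tuple $Y_1,\ldots,Y_n$ in a property T factor
$N$: it is the free product $N\ast L(\F_{n-1})$. This identifies, and
classifies up to isomorphism, the factors of finite free entropy which
Brown's construction produces from such tuples.
\end{abstract}

\maketitle

\section{Introduction}

Free entropy dimension and non-microstates free entropy are both defined
by adding noise. One replaces self-adjoints $Y=(Y_1,\ldots,Y_n)$ by
$Y+\epsilon S$, where $S$ is a semicircular family free from $Y$. Brown
\cite{brown} used this operation to answer a question of Shlyakhtenko.
Gaboriau's theorem that attained cost forces a free product structure
\cite{gaboriau} had suggested that a tuple of finite free entropy should
generate a free group factor. Brown showed that if $Y$ generates a
property T factor $N\subset R^\omega$ then, for small $\epsilon$, the
tuple $Y+\epsilon S$ has finite free entropy while $W^*(Y+\epsilon S)$
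lacks the Haagerup property.

His proof is a semicontinuity argument, and it leaves the algebras
themselves unidentified.

\begin{center}
{\em Which factor is $W^*(Y_1+\epsilon S_1,\ldots,Y_n+\epsilon S_n)$?}
\end{center}

We answer this when $Y$ is a Kazhdan tuple, meaning that $Y$ itself
witnesses property T. Every property T factor has such a tuple, and for a
property T group any finite generating set provides one. The answer
(Theorem \ref{thm:main}) is that for all small $\epsilon>0$
$$W^*(Y_1+\epsilon S_1,\ldots,Y_n+\epsilon S_n)\cong N\ast L(\F_{n-1}).$$
The free factor $N$ appears as $uNu^*$ for a unitary with
$\|u-1\|=O(\epsilon)$. No embedding into $R^\omega$ is assumed. Thus the
free product structure suggested by Gaboriau's theorem is present even in
these counterexamples. The $n$ variables split into one dimension, carried
by $N$, and $n-1$ free ones. The free group factors are now known to be
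isomorphic \cite{openai}, so it follows that the isomorphism class of $N$
is a complete invariant of the perturbed algebra.

The closest earlier isomorphism theorems come from free transport
\cite{GS}, \cite{DGS}, \cite{JLS}. They apply to small perturbations of a
semicircular family, or to suitably convex potentials, and the algebra
they produce is always a free group factor. Here it is the semicircular
part which is small, and Brown's theorem rules out any transport to a
semicircular family. The recent isomorphisms of \cite{openai},
\cite{dima:iso} start from a given free family and move it by trace
preserving flows, whereas our task is to find a free family in the first
place.

The geometric picture is that the unitary orbit of $Y$ has a tubular
neighborhood, that $Y+\epsilon S$ lies in it, and that the normal space
consists of $n-1$ copies of the coarse bimodule. Section 2 collects the
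background. Section 3 gives a criterion for the algebras along a path to
be isomorphic. Section 4 constructs the tubular coordinates and shows that
they can be read off from $Y+\epsilon S$. Section 5 checks the criterion
for the normal coordinate and proves the main theorem. The last section
explains what remains open.

\section{Conventions, Definitions and Background}

All von Neumann algebras carry a faithful normal tracial state $\tau$.
Embeddings are unital and preserve $\tau$, and $E_A$ is the trace
preserving conditional expectation onto $A$. For a tuple we put
$\|x\|_2^2=\sum_j\|x_j\|_2^2$, and maps are applied to tuples entrywise.
On a Hilbert bimodule, $L_x$ and $R_x$ are left and right multiplication.
Semicircular families are free, centered and of variance one.

\subsection{Property T}

\begin{subdefn}
Self-adjoints $Y_1,\ldots,Y_n$ in a separable II$_1$-factor $N$ form a
{\em Kazhdan tuple}, with constant $\kappa>0$, if every vector $\xi$ in
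every Hilbert $N$-bimodule satisfies
\begin{equation}\label{eq:kazhdan}
\kappa^2\|\xi-P_0\xi\|^2\le\sum_j\|Y_j\xi-\xi Y_j\|^2 .
\end{equation}
Here $P_0$ is the projection onto the $N$-central vectors.
\end{subdefn}

By \cite[Proposition 1]{CJ}, $N$ has property T if and only if it has a
Kazhdan tuple. Such a tuple generates $N$, as one sees by applying
\eqref{eq:kazhdan} to the Jones projection of $W^*(Y)$. In particular
$n\ge2$. If $\Gamma$ is an i.c.c.\ group with property T, the real and
imaginary parts of any finite generating set form a Kazhdan tuple in
$L(\Gamma)$. Indeed, \eqref{eq:kazhdan} is then the spectral gap of the
conjugation representation.

Put $D_j=L_{Y_j}-R_{Y_j}$ and $\Delta=\sum_jD_j^2$. Then
\eqref{eq:kazhdan} says that $P_0$ is the kernel projection of $\Delta$
and that $\Delta\ge\kappa^2(1-P_0)$. We also regard $D_j$ and $\Delta$ as
elements of $N\otimes_{\min}N^{\op}$. The coarse bimodule has no nonzero
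central vector, so $\Delta$ is invertible in this C$^*$-algebra and
$\|\Delta^{-1}\|\le\kappa^{-2}$.

\subsection{Semicircular Families over $N$}\label{sec:fock}

Let $\M=N\ast W^*(S_1,\ldots,S_n)$. We recall its Fock space description
from \cite{dima:Avalued}. One has
$$L^2(\M)=\bigoplus_{m\ge0}\ \bigoplus_{j_1,\ldots,j_m}
L^2(N)^{\otimes(m+1)},$$
and we write elementary tensors as $b_0|_{j_1}b_1\cdots|_{j_m}b_m$. The
trace vector $\Omega$ is $1\in L^2(N)$. The left and right actions of $N$
are on the first and last legs. If $\ell_j\zeta=1|_j\zeta$, then
$$S_j=\ell_j+\ell_j^*,\qquad \ell_i^*b\ell_j=\delta_{ij}\tau(b)\quad(b\in N).$$

The summands with $m\ge1$ are multiples of the coarse bimodule, so the
only $N$-central vectors are the scalars. If $\M\subset\cQ$ then
$L^2(\M)$ reduces $\Delta$, and hence in $L^2(\cQ)$ we still have
\begin{equation}\label{eq:central}
P_0x=\tau(x)1\qquad(x\in\M).
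\end{equation}

Let $\mathcal H$ be the part with $m=1$, that is, the closed span of the
$NS_jN$. Self-adjoint elements of $\M\cap\mathcal H$ form $N$-valued
semicircular families. Their moments are sums, over non-crossing pairings,
of iterated covariances $b\mapsto E_N(xby)$. The $L^2$-space of the
algebra which such a family generates with $N$ is the Fock space of the
bimodule it generates. This gives the following fact.

\begin{subthm}[cf.\ \cite{dima:Avalued}]\label{thm:fock}
Let $Z$ be a self-adjoint tuple in $\M\cap\mathcal H$. Suppose that the
closed $N$-bimodule generated by $Z$ is also generated by self-adjoint
vectors $s_1,\ldots,s_m$ with
$\langle as_ib,s_k\rangle=\delta_{ik}\tau(a)\tau(b)$ for $a,b\in N$. Then
$s$ is a semicircular family free from $N$, and
$W^*(N,Z)=W^*(N,s)=N\ast L(\F_m)$.
\end{subthm}

\subsection{Free Products and Free Entropy}

The next three results are needed only for the corollaries. The first is a
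consequence of \cite[Theorem 3.9]{voiculescu:asymptotic}.

\begin{subthm}[\cite{brown}]\label{thm:entropy}
If $W^*(Y)$ embeds into $R^\omega$, then $\chi(Y+\epsilon S)>-\infty$ for
every $\epsilon>0$.
\end{subthm}

\begin{subthm}[{\cite[Theorems 0.1 and 1.1]{IPP}}]\label{thm:IPP}
Let $M=M_1\ast M_2$, where the $M_i$ are II$_1$-factors. Every irreducible
property T subfactor of $M$ is unitarily conjugate into $M_1$ or $M_2$. A
unitary $v\in M$ with $vM_1v^*\subset M_1$ belongs to $M_1$.
\end{subthm}

\begin{subthm}[\cite{openai}]\label{thm:iso}
$L(\F_m)\cong L(\F_2)$ for all $m\ge2$.
\end{subthm}

\section{Paths of von Neumann Algebras}

In this section $N$ may be any separable subalgebra of any tracial von
Neumann algebra $\M$.

\begin{prop}\label{prop:path}
Let $Z_t$, $0\le t\le a$, be a norm $C^2$ path of self-adjoint $n$-tuples
in $\M$. Put $A_t=W^*(N,Z_t)$ and $V_t=E_{A_t}(\dot Z_t)$. Assume there is
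a constant $K$ such that
\begin{equation}\label{eq:lip}
\|\pi(V_t)-\pi'(V_t)\|_2\le K\|\pi(Z_t)-\pi'(Z_t)\|_2
\end{equation}
whenever $0<t<a$ and $\pi,\pi'$ are embeddings of $A_t$ into a common
algebra which agree on $N$. Then there is an isomorphism $A_0\to A_a$
which is the identity on $N$.
\end{prop}

\begin{proof}
We first construct an algebra $\cP\supset N$ and embeddings
$\pi_t:A_t\to\cP$, equal to the identity on $N$, such that
$z_t=\pi_t(Z_t)$ is Lipschitz and
\begin{equation}\label{eq:ode}
\dot z_t=\pi_t(V_t)\quad\text{in }L^2(\cP)^n\text{ for almost every }t.
\end{equation}

Let $q$ range over the $n$-tuples of noncommutative polynomials with
coefficients in a fixed countable, weakly dense, unital
$\mathbb Q[i]$-$*$-subalgebra of $N$. Put $g_q(t)=\|V_t-q(Z_t)\|_2$, so
that $\inf_qg_q(t)=0$ for each $t$. The functions
$$h_q(t)=2\re\langle\dot Z_t,q(Z_t)\rangle-\|q(Z_t)\|_2^2$$
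are continuous, and $g_q^2=\sup_{q'}h_{q'}-h_q$. Hence each $g_q$ is a
bounded Borel function.

Given a partition $0=t_0<\cdots<t_m=a$, write $[r]=t_i$ for
$t_i\le r<t_{i+1}$. There is a sequence of partitions, with mesh
$\delta\to0$, along which
\begin{equation}\label{eq:riemann}
\int_0^a|g_q([r])-g_q(r)|\,dr\to0\quad\text{for every }q.
\end{equation}
Indeed, for a randomly shifted grid of mesh $\delta$ the expected value of
this integral tends to zero, by continuity of translation in $L^1$. One
then diagonalizes over $q$.

For one such partition, take copies $\M_i$ of $\M$ and form the iterated
amalgamated free product
$$\M_0\ast_{A_{t_1}}\M_1\ast_{A_{t_2}}\cdots\ast_{A_{t_{m-1}}}\M_{m-1}.$$
For $t_i\le t\le t_{i+1}$ embed $A_t$ into $\M_i$, and let $z_t$ be the
image of $Z_t$. This is consistent at the partition points, and $z$ has
the same Lipschitz bound as $Z$. Let $\eta_i$ be the copy of
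$\dot Z_{t_i}-V_{t_i}$ in $\M_i$. It is orthogonal to $A_{t_i}$, hence to
the algebra generated by $\M_0,\ldots,\M_{i-1}$. So the $\eta_i$ are
pairwise orthogonal and uniformly bounded, which gives
$\|\sum c_i\eta_i\|_2=O(\sqrt\delta)$ whenever $0\le c_i\le t_{i+1}-t_i$.
For $t_i<r<t_{i+1}$ we also have
$$\|\dot z_r-\eta_i-q(z_r)\|_2\le g_q(t_i)+O(\delta),$$
with an error term depending on $q$. Integrate this from $s$ to $t$, and
pass to the tracial ultraproduct $\cP$ along our sequence of partitions.
By \eqref{eq:riemann} and equicontinuity, the resulting embeddings $\pi_t$
satisfy
$$\Big\|z_t-z_s-\int_s^tq(z_r)\,dr\Big\|_2\le\int_s^tg_q(r)\,dr
\qquad(s<t).$$
Almost every $t$ is a point of $L^2$-differentiability of $z$ and a
Lebesgue point of every $g_q$. At such a point
$\|\dot z_t-q(z_t)\|_2\le g_q(t)$, and so
$\|\dot z_t-\pi_t(V_t)\|_2\le2g_q(t)$. Taking the infimum over $q$ proves
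\eqref{eq:ode}.

Now fix $s\in\{0,a\}$, and let $z,z'$ be the two copies of the path in
$\cP\ast_{\pi_s(A_s)}\cP$. They agree at time $s$. By \eqref{eq:ode} and
\eqref{eq:lip}, $\|\dot z_t-\dot z'_t\|_2\le K\|z_t-z'_t\|_2$ almost
everywhere, so $z=z'$ by Gronwall's lemma. The two copies of $\cP$
intersect in $\pi_s(A_s)$, and therefore $\pi_t(A_t)\subset\pi_s(A_s)$ for
all $t$. Using both values of $s$, we get $\pi_0(A_0)=\pi_a(A_a)$.
\end{proof}

\begin{rem}
Following the velocity field of a path of laws is a classical way to
construct transport maps (see \cite{KM}), and it is used in free
probability in \cite{DGS}, \cite{JLS}. The first half of the proof is an
analogue of the superposition principle \cite[Chapter 8]{AGS}. What
matters for us is that the velocity need only be defined on exact copies
of $Z_t$, and need only be Lipschitz for the 2-norm.
\end{rem}

\section{Tubular Coordinates}

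From now on $Y$ is a Kazhdan tuple in $N$, and $\M$ is as in Section
\ref{sec:fock}. Constants $C$, and the meaning of ``small'', depend only
on $n$, $\kappa$ and $\max_j\|Y_j\|$.

We will need to invert $\Delta$ with control of the operator norm, which
\eqref{eq:kazhdan} does not provide. The next lemma supplies spaces on
which this can be done. The estimate in it is of the free Khintchine type
(cf.\ \cite{RX}).

\begin{lem}\label{lem:spaces}
There are $N$-bimodules $N=\cX_0\subset\cX_1\subset\cdots\subset\M$, and a
norm $|\cdot|$ on their union extending the norm of $N$, such that the
following hold for $x\in\cX_k$.
\begin{enumerate}
\item $\|x\|\le(k+1)|x|$ and $\|E_N(x)\|\le|x|$.
\item $|bxb'|\le\|b\|\,|x|\,\|b'\|$ for $b,b'\in N$.
\item $S_ix\in\cX_{k+1}$ and $|S_ix|\le3|x|$.
\item If $E_N(x)=0$, then $x=\Delta y$ for some $y\in\cX_k$ with
$E_N(y)=0$ and $|y|\le\kappa^{-2}|x|$.
\end{enumerate}
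\end{lem}

\begin{proof}
Let $\cW_k$ be the span of the words $b_0S_{j_1}b_1\cdots S_{j_m}b_m$ with
$b_i\in N$ and $m<k$. Thus $\cW_0=0$. For $a\in\cW_k$ define operators on
$L^2(\M)$ by
$$c_j(a)\zeta=(a\Omega)|_j\zeta,\qquad\theta_j(a)=a\ell_j^*+c_j(a).$$
The definition of the $\ell_i$ gives, for $b\in N$,
\begin{equation}\label{eq:theta}
\begin{gathered}
\theta_j(1)=S_j,\qquad b\,\theta_j(a)=\theta_j(ba),\\
S_i\theta_j(a)=\theta_j(S_ia)+\delta_{ij}\tau(a).
\end{gathered}
\end{equation}
By induction on word length, $\theta_j(a)\in\M$. For
$\Psi=\sum_ra_r\otimes b_r^{\op}\in\cW_k\odot N^{\op}$ put
$\Theta_j(\Psi)=\sum_r\theta_j(a_r)b_r$. We claim that
\begin{equation}\label{eq:khintchine}
\|\Theta_j(\Psi)\|\le(k+1)\|\Psi\|_{\min}.
\end{equation}
First,
$$\Big\|\sum_ra_r\ell_j^*b_r\Big\|^2
=\Big\|\sum_{r,s}\tau(b_rb_s^*)a_ra_s^*\Big\|
=\|(\id\otimes\tau)(\Psi\Psi^*)\|\le\|\Psi\|^2_{\min}.$$
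Next, let $Q_m$ project onto the part of $L^2(\M)$ of degree $m$, and
write $c_j(a)=\sum_{m<k}c_j^m(a)$, where
$c_j^m(a)\zeta=(Q_ma\Omega)|_j\zeta$. For each $m$,
\begin{align*}
\Big\|\sum_rc_j^m(a_r)b_r\Big\|^2
&=\Big\|\sum_{r,s}\langle Q_ma_r\Omega,Q_ma_s\Omega\rangle b_s^*b_r\Big\|\\
&\le\Big\|\sum_{r,s}\tau(a_s^*a_r)b_s^*b_r\Big\|
=\|(\tau\otimes\id)(\Psi\Psi^*)\|\le\|\Psi\|^2_{\min}.
\end{align*}
This proves \eqref{eq:khintchine}. Hence $\Theta_j$ extends to the closure
$\mathcal E_k$ of $\cW_k\odot N^{\op}$ in $\M\otimes_{\min}N^{\op}$.

Let $\cX_k$ consist of the elements $x=b+\sum_j\Theta_j(\Psi_j)$ with
$b\in N$ and $\Psi_j\in\mathcal E_k$. Splitting off the last leg
identifies $L^2(\M)$ with
$L^2(N)\oplus\bigoplus_jL^2(\M)\otimes L^2(N)$, and takes $x\Omega$ to
$(b,\Psi_1,\ldots,\Psi_n)$. So the expression for $x$ is unique and
$b=E_N(x)$. Put $|x|=\|b\|+\sum_j\|\Psi_j\|_{\min}$.

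Now (1) follows from \eqref{eq:khintchine}. Each $\Theta_j$ intertwines
left multiplication by $b\otimes b'^{\op}$ with $L_bR_{b'}$. This gives
(2), and it gives (4) with $y=\sum_j\Theta_j(\Delta^{-1}\Psi_j)$. Finally,
by \eqref{eq:theta}, $S_ib=\Theta_i(1\otimes b^{\op})$ and
$$S_i\Theta_j(\Psi)=\Theta_j((S_i\otimes1)\Psi)
+\delta_{ij}(\tau\otimes\id)(\Psi),$$
where the last term is viewed in $N$. Since $\|S_i\|=2$, this gives (3).
\end{proof}

We next solve an eigenvalue problem by perturbation theory. The eigenvalue
is allowed to lie in $N$, which spares us from inverting $\Delta$ on $N$
itself.

\begin{lem}\label{lem:psi}
On a small disc about $0\in\mathbb C$ there are norm holomorphic functions
$\psi_z\in\M$ and $\Lambda_z\in N$, with
$\|\psi_z-1\|+\|\Lambda_z\|\le C|z|$, such that $B_z\psi_z=0$, where
$$B_z=\sum_j(L_{Y_j+zS_j}-R_{Y_j})^2-R_{\Lambda_z}.$$
The derivative of $\psi_z$ at $0$ is $-\Delta^{-1}\sum_jD_jS_j$.
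\end{lem}

\begin{proof}
Write the sum of squares as $\Delta+zK_1+z^2K_2$, with
$$K_1=\sum_j(L_{S_j}D_j+D_jL_{S_j}),\qquad K_2=\sum_jL_{S_j}^2.$$
We look for $\psi_z=\sum_{k\ge0}z^k\psi^{(k)}$ and
$\Lambda_z=\sum_{k\ge1}z^k\Lambda^{(k)}$ with $\psi^{(k)}\in\cX_k$. Start
from $\psi^{(0)}=1$ and $\psi^{(-1)}=0$. For $k\ge1$ put
$$f_k=K_1\psi^{(k-1)}+K_2\psi^{(k-2)}
-\sum_{i=1}^{k-1}\psi^{(k-i)}\Lambda^{(i)}\in\cX_k.$$
The coefficient of $z^k$ in $B_z\psi_z$ is
$\Delta\psi^{(k)}+f_k-\Lambda^{(k)}$. We make it vanish by taking
$\Lambda^{(k)}=E_N(f_k)$ and choosing $\psi^{(k)}$ by Lemma
\ref{lem:spaces}(4). As $f_1=\sum_jD_jS_j$, the first coefficient is as
stated.

Let $a_k=|\psi^{(k)}|+\|\Lambda^{(k)}\|$, with $a_0=1$ and $a_{-1}=0$. By
Lemma \ref{lem:spaces} there is $C\ge1$ such that
$$a_k\le C\Big(a_{k-1}+a_{k-2}+\sum_{i=1}^{k-1}a_ia_{k-i}\Big).$$
With $r=1/(16C^2)$, the sums $s_m=\sum_{k=1}^ma_kr^k$ satisfy
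$$s_m\le C\big(2r(1+s_{m-1})+s_{m-1}^2\big).$$
By induction $s_m\le1/(2C)$ for all $m$. Since
$\|\psi^{(k)}\|\le(k+1)a_k$, both series converge in norm for
$|z|\le r/2$, with the stated bound.
\end{proof}

The operator $B_z$ makes sense on every Hilbert $\M$-$N$ bimodule, and
$\|B_z-\Delta\|\le C|z|$ there. Hence for small $z$
\begin{equation}\label{eq:gap}
\|B_z\xi\|\ge\tfrac12\kappa^2\|\xi\|\quad\text{whenever }P_0\xi=0.
\end{equation}
Shrink the disc so that $\|\psi_z\psi_{\bar z}^*-1\|\le1/2$ on it. The
tubular coordinates are the bounded holomorphic functions
$$u_z=(\psi_z\psi_{\bar z}^*)^{-1/2}\psi_z,\qquad
Z_z=\frac{u_z^{-1}(Y+zS)u_z-Y}{z},$$
where the singularity at $0$ is removable. For real $\epsilon$, the
element $u_\epsilon$ is a unitary with $\|u_\epsilon-1\|\le C|\epsilon|$,
and $Z_\epsilon$ is self-adjoint. Put $A_\epsilon=W^*(N,Z_\epsilon)$.

\begin{prop}\label{prop:decode}
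For small $\epsilon>0$ we have
$W^*(Y+\epsilon S)=u_\epsilon A_\epsilon u_\epsilon^*$.
\end{prop}

\begin{proof}
We drop the subscript $\epsilon$ and put $M=W^*(Y+\epsilon S)$. The
algebra $u^*Mu$ is generated by $Y+\epsilon Z$, so it suffices to show
that $uNu^*\subset M$.

Let $e$ be the Jones projection of $M\subset\M$, viewed as a vector in the
$\M$-bimodule $L^2\langle\M,e\rangle$. An element of $\M$ commutes with
$e$ exactly when it lies in $M$. All the left multiplications occurring in
$B$ are by elements of $M$, so $B(e\psi)=e(B\psi)=0$. All the right
multiplications are by elements of $N$, so $B(\psi c)=(B\psi)c=0$ for
every $N$-central vector $c$.

As $\|\psi-1\|<1$, the map $c\mapsto P_0(\psi c)$ is invertible on the
space of $N$-central vectors. Choose $c$ with $P_0(\psi c)=P_0(e\psi)$.
Then $\psi c=e\psi$ by \eqref{eq:gap}. Thus $\psi^{-1}e\psi$ is
$N$-central, which means that
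$$\rho(b):=\psi b\psi^{-1}\in M\qquad(b\in N).$$

The element $h=\psi\psi^*$ satisfies $\rho(b)h=h\rho(b^*)^*$, and hence so
does $E_M(h)$. Therefore $\psi^{-1}E_M(h)(\psi^*)^{-1}$ lies in
$N'\cap\M=\mathbb C$. Comparing traces gives $E_M(h)=h$. Consequently
$ubu^*=h^{-1/2}\rho(b)h^{1/2}\in M$.
\end{proof}

The algebra $A_\epsilon$ also makes sense at $\epsilon=0$, where it can be
computed.

\begin{prop}\label{prop:zero}
There is an isomorphism $A_0\cong N\ast L(\F_{n-1})$ which is the identity
on $N$.
\end{prop}

\begin{proof}
The element $\psi^{(1)}=-\Delta^{-1}\sum_jD_jS_j$ is skew-adjoint, because
$\sum_j[Y_j,S_j]$ is skew-adjoint and $\Delta$ commutes with the adjoint.
So $u_z=1+z\psi^{(1)}+O(z^2)$, and
$$Z_{0,i}=S_i-\sum_jD_i\Delta^{-1}D_jS_j.$$
Let $\mathcal N=N\bar\otimes N^{\op}$, and identify $\mathcal H$ with the
left $\mathcal N$-module of rows $L^2(\mathcal N)^n$, the $S_j$ being the
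standard basis. Then the $Z_{0,i}$ are the rows of
$$P=1-(D_i\Delta^{-1}D_j)_{i,j}\in M_n(\mathcal N).$$
This is a projection of unnormalized trace $n-1$.

The adjoint operation on $\mathcal H$ is given entrywise by the conjugate
linear $*$-automorphism $\gamma(a\otimes b^{\op})=b^*\otimes(a^*)^{\op}$
of $\mathcal N$. Since $\gamma(D_j)=-D_j$, we have $\gamma(P)=P$.

Two $\gamma$-fixed projections $p,q$ of equal trace in the factor
$M_n(\mathcal N)$ are equivalent by a $\gamma$-fixed partial isometry.
Indeed, if $0\ne x\in qM_n(\mathcal N)p$, then one of $x+\gamma(x)$ and
$i(x-\gamma(x))$ is nonzero. Its polar part is $\gamma$-fixed, and the
usual exhaustion argument applies.

So there is a $\gamma$-fixed $(n-1)\times n$ matrix $U$ with $U^*U=P$ and
$UU^*=1$. Its rows satisfy the hypotheses of Theorem \ref{thm:fock}.
\end{proof}

\section{The Isomorphism}

It remains to verify \eqref{eq:lip} for the path $Z_\epsilon$. We do this
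in two steps. The velocity is a Lipschitz function of $S$, and any two
copies of $Z_\epsilon$ lift to two copies of $S$ which are comparably
close. Given embeddings $\sigma,\sigma'$ of $\M$, we abbreviate
$\sigma(x)$ and $\sigma'(x)$ to $x$ and $x'$.

\begin{lem}\label{lem:lip}
If $\sigma,\sigma':\M\to\cQ$ agree on $N$, then for small $\epsilon$
$$\|\dot Z_\epsilon-\dot Z'_\epsilon\|_2\le C\|S-S'\|_2.$$
\end{lem}

\begin{proof}
The two embeddings give operators $B_z,B'_z$ on $L^2(\cQ)$, built from the
same $Y$ and the same $\Lambda_z$. By \eqref{eq:central},
$P_0(\psi_z-\psi'_z)=0$. So \eqref{eq:gap} gives, for small complex $z$,
$$\tfrac12\kappa^2\|\psi_z-\psi'_z\|_2\le\|B_z(\psi_z-\psi'_z)\|_2
=\|(B'_z-B_z)\psi'_z\|_2\le C\|S-S'\|_2.$$
The last step uses the operator norm bound on $\psi'_z$. Products and
adjoints are 2-norm Lipschitz on bounded sets, and so is the power series
for $x^{-1/2}$ on $\{\|x-1\|\le1/2\}$. Since
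$u_z^{-1}=\psi_{\bar z}^*(\psi_z\psi_{\bar z}^*)^{-1/2}$, we obtain
$\|z(Z_z-Z'_z)\|_2\le C\|S-S'\|_2$ on a fixed disc. Cauchy's estimate
finishes the proof.
\end{proof}

Fix a small $\epsilon>0$ and drop it from the notation. Put
$$T=Y+\epsilon Z,\qquad\tilde Y=u^*Yu,\qquad\tilde S=u^*Su.$$
Then $T=\tilde Y+\epsilon\tilde S$, and $A=W^*(T)$ by Proposition
\ref{prop:decode}. The next lemma moves $u$ while keeping $A$ fixed. The
motion is Newton's equation on the orbit of $\tilde Y$, with potential
$\|T-\tilde Y\|_2^2/2\epsilon^2$ and a semicircular initial velocity.
Trace preserving polynomial flows were studied in \cite{cyclomorphy}, and
are also central to \cite{openai}.

\begin{lem}\label{lem:flow}
Let $p$ be a semicircular element free from $\M$, and put
$F=i\epsilon^{-2}\sum_j[\tilde Y_j,T_j]$. For $t$ near $0$ there are
embeddings $\alpha_t:\M\to\M\ast W^*(p)$ which fix $A$ pointwise and
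satisfy $\alpha_t(u)=\lambda_tuw_t^*$. Here $\lambda_t$ is a scalar of
modulus one, and $w_t$ is a unitary with
$$w_t=1+itp+\tfrac12t^2(iF-p^2)+O(t^3)$$
in operator norm.
\end{lem}

\begin{proof}
In $\M\ast W^*(p)$, consider the polynomial differential equation
$$\dot w_t=ip_tw_t,\qquad
\dot p_t=i\epsilon^{-2}\sum_j[w_t\tilde Y_jw_t^*,T_j],\qquad
w_0=1,\quad p_0=p.$$
It has a real analytic solution near $0$, with $p_t$ self-adjoint and
$w_t$ unitary, and $w_t$ has the stated expansion. Put
$\tilde Y(t)=w_t\tilde Yw_t^*$ and
$\tilde S(t)=(T-\tilde Y(t))/\epsilon$. We claim that the law of
$(\tilde Y(t),\tilde S(t),p_t)$ does not depend on $t$.

Time differentiation acts on polynomials in $\tilde Y,\tilde S,p$ as the
derivation $\partial=i[p,\cdot\,]+\partial_1+\epsilon^{-1}\partial_2$,
where $\partial_1$ and $\partial_2$ vanish on $\tilde Y$ and
$$\partial_1\tilde S_j=-i[p,\tilde S_j],\quad\partial_1p=0,\qquad
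\partial_2\tilde S_j=i[\tilde Y_j,p],\quad
\partial_2p=i\sum_j[\tilde Y_j,\tilde S_j].$$
By analyticity it suffices to show that $\tau(\partial f)=0$ at time $0$
for every polynomial $f$. At that time the law is that of $(Y,S,p)$, so we
may omit the tildes.

Commutators have trace zero. The derivation $\partial_1$ generates the
trace preserving automorphisms $\id_N\ast\operatorname{Ad}(e^{-itp})$ of
$N\ast W^*(S,p)$. As for $\partial_2$, the family
$(S+t\partial_2S,\,p+t\partial_2p)$ is $N$-valued semicircular, so it is
enough to see that its covariances are constant to first order in $t$. For
$E_N(S_ibS_j)$ and $E_N(pbp)$ this is immediate. For $E_N(S_jbp)$ the
first order term is
$$i\big(\tau(b)Y_j-\tau(Y_jb)\big)+i\big(\tau(bY_j)-\tau(b)Y_j\big)=0,$$
and $E_N(pbS_j)$ follows by taking adjoints. This proves the claim.

Since $\tilde Y,\tilde S$ generate $\M$, there is an embedding $\alpha_t$
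sending them to $\tilde Y(t),\tilde S(t)$. It fixes $T$, hence $A$, and in
particular $Y$. Applying it to $\tilde Y=u^*Yu$ gives
$$\alpha_t(u)^*Y\alpha_t(u)=w_tu^*Yuw_t^*.$$
Thus $\alpha_t(u)w_tu^*$ commutes with $N$. As $N$ is irreducible in
$N\ast W^*(S,p)$, it is a scalar.
\end{proof}

We now use an optimal coupling in the spirit of \cite{BV}, and test it
against this flow.

\begin{prop}\label{prop:couple}
Let $\pi,\pi':A\to\cP$ be embeddings which agree on $N$. There are an
algebra $\cQ\supset\cP$ and extensions $\sigma,\sigma':\M\to\cQ$ of
$\pi,\pi'$ such that $E_\cP\sigma=\pi E_A$, $E_\cP\sigma'=\pi'E_A$ and
$$\|\sigma(S)-\sigma'(S)\|_2\le C\|\pi(Z)-\pi'(Z)\|_2.$$
The constant $C$ does not depend on $\epsilon$.
\end{prop}

\begin{proof}
Call a pair of extensions $\sigma,\sigma':\M\to\cQ$ {\em admissible} if
$\sigma(\M)$ is free from $\cP$ over $\pi(A)$, and $\sigma'(\M)$ is free
from $\cP$ over $\pi'(A)$. This implies the two identities for $E_\cP$.
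Admissible pairs exist, by taking amalgamated free products, and an
ultraproduct of admissible pairs is admissible. So we can choose one which
maximizes $\re\tau(g)$, where $g=u^*u'$.

Adjoin to $\cQ$ a free semicircular $p$, and extend both $\sigma$ and
$\sigma'$ to $\M\ast W^*(p)$ by $p\mapsto p$. We have
$$(\cP\ast_A\M)\ast W^*(p)=\cP\ast_A(\M\ast W^*(p)),$$
and $\alpha_t$ fixes $A$. Hence $\sigma\alpha_t,\sigma'\alpha_t$ is again
an admissible pair. The scalar $\lambda_t$ cancels, and the value of this
pair is
$$\re\tau(g\,w_t'^*w_t)
=\re\tau(g)+\tfrac12t^2\re\tau\big(ig(F-F')\big)+O(t^3).$$
Maximality therefore gives
\begin{equation}\label{eq:second}
\re\sum_j\tau\big(g([\tilde Y_j,T_j]-[\tilde Y'_j,T'_j])\big)\ge0.
\end{equation}

Put $d=\tilde Y-\tilde Y'$. From $T=\tilde Y+\epsilon\tilde S$ we get
$$[\tilde Y_j,T_j]-[\tilde Y'_j,T'_j]
=[\tilde Y_j,\,T_j-T'_j-d_j]+\epsilon[d_j,\tilde S'_j].$$
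Since $Y=Y'$, we have $\tilde Y_jg=g\tilde Y'_j$, and so
$\tau(g[\tilde Y_j,x])=\tau(gd_jx)$ for all $x$. Thus \eqref{eq:second}
becomes
$$\re\sum_j\tau(gd_j^2)\le\re\sum_j\Big(\tau\big(gd_j(T_j-T'_j)\big)
+\epsilon\,\tau\big((g-1)[d_j,\tilde S'_j]\big)\Big).$$
Now $\|g-1\|\le C\epsilon\le1/2$, so the left side is at least
$\frac12\|d\|_2^2$. Also $\|g-1\|_2=\|u-u'\|_2$. It follows that
\begin{equation}\label{eq:d}
\tfrac12\|d\|_2\le\|T-T'\|_2+4\sqrt n\,\epsilon\|u-u'\|_2.
\end{equation}

In the other direction, $P_0(u-u')=0$ by \eqref{eq:central}, and
$$[Y_j,u-u']=ud_j+(u-u')(\tilde Y'_j-Y_j),\qquad
\|\tilde Y'_j-Y_j\|\le C\epsilon.$$
For small $\epsilon$, \eqref{eq:kazhdan} then yields
$\|u-u'\|_2\le2\kappa^{-1}\|d\|_2$. Combining this with \eqref{eq:d}, we
find for small $\epsilon$ that
$$\|u-u'\|_2\le8\kappa^{-1}\|T-T'\|_2.$$
Finally $\epsilon S=uTu^*-Y$, and hence
$$\epsilon\|S-S'\|_2\le C\|T-T'\|_2=C\epsilon\|Z-Z'\|_2.\qedhere$$
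\end{proof}

\begin{thm}\label{thm:main}
Let $N$ be a II$_1$-factor with property T, let $Y_1,\ldots,Y_n$ be a
Kazhdan tuple in $N$ with constant $\kappa$, and let $S_1,\ldots,S_n$ be a
semicircular family free from $N$. There are $\epsilon_0,C>0$, depending
only on $n$, $\kappa$ and $\max_j\|Y_j\|$, such that for
$0<\epsilon\le\epsilon_0$
$$W^*(Y_1+\epsilon S_1,\ldots,Y_n+\epsilon S_n)\cong N\ast L(\F_{n-1}).$$
Moreover, there is a unitary $u\in W^*(N,S)$ with $\|u-1\|\le C\epsilon$
such that the isomorphism takes $ubu^*$ to $b$ for every $b\in N$.
\end{thm}

\begin{proof}
Choose $\epsilon_0$ so small that all the preceding results apply. Let
$0<t<\epsilon_0$, and let $\pi,\pi':A_t\to\cP$ agree on $N$. Take
$\sigma,\sigma'$ from Proposition \ref{prop:couple}. With
$V_t=E_{A_t}(\dot Z_t)$, Lemma \ref{lem:lip} gives
\begin{align*}
\|\pi(V_t)-\pi'(V_t)\|_2
&=\|E_\cP(\sigma(\dot Z_t)-\sigma'(\dot Z_t))\|_2\\
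&\le C\|\sigma(S)-\sigma'(S)\|_2\le C^2\|\pi(Z_t)-\pi'(Z_t)\|_2.
\end{align*}
By Proposition \ref{prop:path}, $A_\epsilon\cong A_0$ by an isomorphism
fixing $N$. Propositions \ref{prop:decode} and \ref{prop:zero} complete
the proof.
\end{proof}

\begin{rem}
The unitary cannot be omitted. The embeddings $\alpha_t$ fix
$u^*W^*(Y+\epsilon S)u$ but move $u^*Yu$, so $N$ itself is not contained
in $W^*(Y+\epsilon S)$. On the other hand, the whole unit ball of $N$ lies
within operator norm distance $2C\epsilon$ of that algebra. This is a
uniform version of the pointwise approximation used in \cite{brown}.
\end{rem}

\begin{cor}\label{cor:classify}
Let $Y$ and $Y'$ be Kazhdan tuples, of any lengths, in factors $N$ and
$N'$, and let $\epsilon,\epsilon'>0$ be small. Then
$W^*(Y+\epsilon S)\cong N\ast L(\F_2)$, and
$$W^*(Y+\epsilon S)\cong W^*(Y'+\epsilon'S')
\quad\Longleftrightarrow\quad N\cong N'.$$
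\end{cor}

\begin{proof}
Write $N=M_2(N_0)$. For $m\ge1$ the standard compression formula (cf.\
\cite{DR}) reads
$$N\ast L(\F_m)\cong M_2(N_0\ast L(\F_{4m})).$$
By Theorem \ref{thm:iso} this does not depend on $m$. This proves the
first assertion and one implication.

Conversely, suppose that $N\ast L(\F_2)=N'\ast L(\F_2)$. Both $N$ and $N'$
are irreducible in this factor, and neither embeds into $L(\F_2)$
\cite{CJ}. Theorem \ref{thm:IPP} provides unitaries $v,v'$ with
$vNv^*\subset N'$ and $v'N'v'^*\subset N$. It also shows that $v'v\in N$,
so both inclusions are equalities.
\end{proof}

\begin{cor}
Let $N$ be a II$_1$-factor with property T. Then $N\ast L(\F_2)$ is
generated by a tuple of finite free entropy if and only if $N$ embeds into
$R^\omega$.
\end{cor}

\begin{proof}
If $N\subset R^\omega$, combine Theorem \ref{thm:entropy} with Corollary
\ref{cor:classify}. Conversely, a tuple of finite free entropy has
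microstates, so the algebra it generates embeds into $R^\omega$.
\end{proof}

\section{Beyond Property T?}

We have not classified all factors generated by tuples of finite free
entropy. Theorem \ref{thm:main} also says nothing about large $\epsilon$,
or about generators of a property T factor which fail \eqref{eq:kazhdan}.
Part of the proof is more general, however. The construction of
$u_\epsilon$ and $Z_\epsilon$, and the computation of $A_0$, use only that
$\Delta$ is invertible on the coarse bimodule. This holds for the
generators of any finitely generated nonamenable i.c.c.\ group.

\begin{center}
{\em For which nonamenable groups is
$W^*(Y+\epsilon S)\cong L(\Gamma)\ast L(\F_{n-1})$ when $\epsilon$ is
small?}
\end{center}

Property T entered through bimodules over which we have no other control:
the basic construction in Proposition \ref{prop:decode}, and the couplings
of Section 5. If $\Gamma$ has positive first $L^2$ Betti number, then
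there are infinitesimal deformations of $Y$ transverse to its orbit. In
that case the geometric picture suggests that the normal space should have
dimension $n-1-\beta_1^{(2)}(\Gamma)$. We have no proof of such a
statement.

\end{document}
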